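\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lev}{lev}

\title{A polynomial-time approximation scheme for\\ finite-horizon Bayesian bandits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme for the undiscounted
finite-horizon multi-armed bandit problem with independent arms, arbitrary
priors and rewards in a fixed finite set. This includes the classical
Bernoulli bandit, for which the best guarantee known to us was one half of the
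optimal reward. The method quantizes a jump chain embedded in the posterior
process. It yields both an approximation of the value and a computable
$\eps$-optimal policy. An example shows why the usual linear relaxation cannot
certify more than one half.
\end{abstract}

\section{Introduction}

This paper is concerned with computing nearly Bayes-optimal policies for the
finite-horizon multi-armed bandit problem. We show that any fixed fraction
$1-\eps$ of the optimal expected reward can be obtained in time polynomial in
the number of arms and in the horizon.

The problem goes back to Thompson \cite{Th} and Robbins \cite{Ro}, and its
Bayesian dynamic program to \cite{Be,BJK}. Each of $n$ arms has an unknown
reward distribution, drawn independently from a known prior. A player makes
$T$ pulls, observes each reward, and maximizes the expected total. The dynamic
program has exponentially many states. With geometric discounting the Gittins
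index avoids this difficulty \cite{Gi}, but with a finite horizon index rules
are in general not optimal \cite{BF}.

Asymptotic optimality is known when the arms and priors are fixed and
$T\to\infty$ \cite{La}, and in a variant where a fixed proportion of many arms
is pulled in each period \cite{BS}. Guarantees valid for all instances began
with the work of Guha and Munagala on budgeted learning \cite{GM07}. Constant
factors for the finite-horizon problem were obtained in \cite{GKN,FM}, and
\cite{Ma} treats more general arms. The result closest to ours is the ratio
$1/2-\eps$ of \cite{GM13}. It is proved against the relaxation in which the
horizon is respected only in expectation \cite{Wh}, and $1/2$ is the limit of
that relaxation, already for Bernoulli arms. To our knowledge no better ratio
was available for Bernoulli arms with general priors.

Approximation schemes do exist for adaptive problems in which each item is
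used once. In \cite{BGK,LY,FLX} the optimal decision tree is replaced by a
tree with boundedly many blocks, and each block is described by an additive
signature. We use this device too. These results do not cover bandits, where
an unbounded number of arms may be left half explored and resumed later.

Our starting point is the method of de Saporta, Dufour and Gonzalez \cite{SDG}
for optimal stopping of piecewise deterministic Markov processes, which builds
on \cite{BP}. They observe the process at its jumps and quantize the embedded
chain. Time is discretized on grids adapted to the path. The discontinuities
are handled by keeping a margin that is crossed with small probability. Two
obstacles prevent a direct application to bandits.

First, the posterior process is piecewise deterministic only when nonzero
rewards are rare. When they are frequent, we call a jump the discovery of an
arm that sets a new record, on a finite scale of levels. We then prove that
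the aggregate motion between such jumps can be reproduced by letting the arms
act independently, even though an optimal policy couples them.

Second, a post-jump location specifies the state of all $n$ arms, and so lies
in a space of unbounded dimension. In the frequent case the previous step
reduces it to the record level. In the rare case we colour the arms at random
and discard the whole colour class of an arm that jumps, except for that arm.
The identity of the arm then becomes irrelevant, and its posterior can be
quantized on a grid of bounded size.

In addition, the first step applies to general martingale arms whose
information is exhausted within a small fraction of the horizon. We make no
claim for martingale arms without such a restriction. The guarantees concern
reward rather than regret, and the constants are far too large for practical
use.

Section \ref{s:def} gives the model. Section \ref{s:pb} states the main
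results and reduces them to two regimes. The approximate value is defined in
Section \ref{s:approx} and compared with the true one in Section \ref{s:err}.
The policy is constructed in Section \ref{s:pol}, and Section \ref{s:ex}
contains an example. Two auxiliary proofs are in the Appendix.

\section{Definitions and assumptions}\label{s:def}

\subsection{Definition of a bandit}

An \emph{arm} is a Markov chain that moves only when it is pulled. A pull in
state $x$ has conditional expected reward $r(x)\ge0$, called the \emph{mean}.
Arm $i$ carries a random variable $\theta_i$ such that its mean always equals
the conditional expectation of $\theta_i$ given its trajectory so far. The $n$
arms, with their variables $\theta_i$, are independent.

A \emph{policy} chooses each pull from the past observations. It may randomize
and may stop early. If it pulls arm $i$ a total of $N_i$ times, its expected
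reward is
\begin{equation}\label{wald}
\E\sum_i\theta_iN_i .
\end{equation}
A \emph{stopping rule} for an arm is a stopping time of its trajectory that
may use randomness independent of the arm. For every policy, $N_i$ is a
stopping rule for arm $i$.

\subsection{Assumptions}

We work under one of the following two assumptions.

\begin{assumption}[Bayesian arms]\label{A}
Rewards lie in a fixed finite set $\mathcal A$ of nonnegative rationals. Given
an unknown law on $\mathcal A$, drawn from an arbitrary prior, the rewards of
arm $i$ are i.i.d.\ with that law, and $\theta_i$ is its expectation. The
state is the histogram of the observed rewards. The prior probability of any
sequence of at most $4T$ rewards is a rational number computable in polynomial
time.
\end{assumption}

This covers Beta, Dirichlet and finitely supported priors with rational
parameters, and their finite mixtures. After scaling we assume
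$0\in\mathcal A\subset\{0\}\cup[1,b]$. A nonzero reward is a \emph{hit}. The
sequence of rewards of an arm is its \emph{tape}.

\begin{assumption}[Arms of depth $L$]\label{B}
Each arm is an explicitly given finite chain with rational data, whose mean is
a martingale and which does not move after $L\ge1$ pulls.
\end{assumption}

Here $\theta_i$ is the final mean. We include the number of pulls, up to $L$,
in the state, and call an arm \emph{finished} after $L$ pulls.

\section{Finite-horizon problem}\label{s:pb}

Let $V$ be the largest expected reward of a policy with at most $T$ pulls.
Polynomial time means polynomial in $n$, $T$ and the input length, both for
computing a policy and for running it.

\begin{theorem}\label{main}
Under Assumption \ref{A}, for every fixed $\eps>0$, a policy with at most $T$
pulls and expected reward at least $(1-\eps)V$ can be computed in polynomial
time.
\end{theorem}

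\begin{theorem}\label{short}
For every $\eps>0$ there is $\gamma>0$ such that the same conclusion holds
under Assumption \ref{B} whenever $L\le\gamma T$. The degree of the polynomial
does not depend on $\eps$.
\end{theorem}

Errors will be measured against the standard relaxation \cite{Wh,GM13}. Let
$U$ be the maximum of \eqref{wald} over stopping rules $N_i\le T$ with
$\sum_i\E N_i\le T$. This is a linear program of polynomial size in the
probabilities of pulling each arm in each state. Set $\mu=U/T$; we may assume
$\mu>0$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{scale}
One has $V\le\mu T\le16V$. If $\sigma_i$ are bounded stopping rules and $r_i$
is the mean of arm $i$ after $\sigma_i$ pulls, then
\begin{equation}\label{excess}
\sum_i\E(r_i-\mu)^+\le\mu\Big(1+\frac1T\sum_i\E\sigma_i\Big).
\end{equation}
\end{lemma}

If $\sum_i\sigma_i\le3T$, it follows that for $M>1$
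\begin{equation}\label{conseq}
\sum_i\E(r_i-\mu)^+\le4\mu,\qquad \E\max_ir_i\le5\mu,\qquad
\sum_i\P(r_i\ge M\mu)\le\frac4{M-1}.
\end{equation}
Thus each of the first $3T$ pulls of any policy earns at most $5\mu$ in
expectation. In particular, a policy with at most $T'\in[T,3T]$ pulls earns at
most $15\mu T$, and loses at most $5\mu(T'-T)$ when stopped at time $T$.

\begin{lemma}\label{product}
Let $a_i,a_i'\ge0$ be functions of the observed trajectory of arm $i$. Suppose
that $\E\sum_ia_i\le\alpha$ and $\E\sum_ia_i'\le\alpha'$ at the end of every
policy with at most $3T$ pulls. Then every such policy satisfies
$\E\sum_{i\ne j}a_ia_j'\le4\alpha\alpha'$.
\end{lemma}

From now on $1/\eps\ge10$ is an integer, $M=1/\eps$, and the constants in
$O(\cdot)$ are absolute. By Lemma \ref{scale} it suffices to achieve the error
$O(\eps)\mu T$ and rescale $\eps$.

\begin{lemma}\label{trunc}
Let $0<\gamma<1$ and $N_0=64b\gamma^{-3}\eps^{-2}$. Suppose that Assumption
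\ref{A} holds and $\mu T>N_0$. Put $\ell=\lfloor\gamma T/2\rfloor$. Ignoring
all observations of each arm after its first $2\ell$ decreases $V$ by at most
$\eps\mu T$.
\end{lemma}

\begin{proof}
Since $\mu\le b$, one has $\ell\ge\gamma T/4$. Let $\bar\theta_i$ be the mean
after $2\ell$ observations. Run an optimal policy, replacing the later
observations by samples from their predictive law. This earns
$\E\sum_i\bar\theta_iN_i$, where the $N_i$ are those of the optimal policy.

The event $E_i=\{N_i>\ell\}$, and the value of $N_i$ outside it, depend on
tape $i$ only through its first $\ell$ entries. The loss is therefore at most
$T\sum_i\E[|\theta_i-\bar\theta_i|;E_i]$. Comparing $\bar\theta_i$ with the
average of the entries $\ell+1,\dots,2\ell$ gives
\[
\E[(\theta_i-\bar\theta_i)^2;E_i]\le\frac b\ell\,\E[\theta_i;E_i].
\]
Moreover $\sum_i\P(E_i)\le T/\ell$ and $\sum_i\E[\theta_i;E_i]\le V/\ell$. By
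the Cauchy--Schwarz inequality the loss is at most
$(T/\ell)^{3/2}(b\mu T)^{1/2}\le\eps\mu T$.
\end{proof}

The truncated arms have depth at most $\gamma T$. Two regimes thus remain:
\emph{short arms} (Assumption \ref{B} with $L\le\gamma T$) and \emph{rare
rewards} (Assumption \ref{A} with $\mu T\le N_0$).

\section{Approximation of the value function}\label{s:approx}

In each regime we define a number $\widehat V$ computable in polynomial time.

\subsection{Short arms}\label{s:short}

Set $K=\eps^{-2}$, $D=\eps^{-3}$ and $\Delta=\lceil T/D\rceil$. Four more
constants are chosen in the order $B,\kappa,\eta,\gamma$. The first is large
in terms of $\eps$, with $B\ge M+5$. Each of the others is small in terms of
the preceding ones, and $\gamma\le\eta^2$. We write $o(1)$ for quantities that
tend to zero with $\eta$, for fixed $\eps,B,\kappa$, uniformly over instances.
Since $T\ge1/\gamma$, we may assume $(D+K)\Delta\le2T$.

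A final mean is quantized into a \emph{level}, and its large values are
recorded by an \emph{excess}:
\[
\lev(\theta)=\min\{\lfloor\theta/(\eps\mu)\rfloor,K\},\qquad
e(\theta)=(\theta-M\mu)^+ .
\]
Then $0\le\theta-\eps\mu\lev(\theta)-e(\theta)\le\eps\mu$.

\begin{definition}
An unfinished state $x$ is \emph{$k$-quiet} if
$\P_x(\lev(\theta)>k)+\E_xe(\theta)/\mu\le\eta$. A \emph{$k$-move} from such a
state pulls the arm once and then, unless the new state is $k$-quiet, pulls it
until it is finished. The move \emph{jumps} if it finishes the arm with level
greater than $k$. Its \emph{signature} is $s=(\tau,\rho,g,h_k,\dots,h_K)$,
where
\begin{align*}
\tau&=\E_x[\text{number of pulls}]/T,& \rho&=r(x)/(\mu T),\\
g&=\E_x[e(\theta);\text{ finished}]/\mu,&
h_j&=\P_x(\text{finished},\ \lev(\theta)>j).
\end{align*}
We put $|s|=\tau+\rho+g+h_k$, so that $\|s\|_\infty\le|s|$.
\end{definition}

A $k$-quiet state is $k'$-quiet for $k'\ge k$. A move takes more than one pull
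with probability at most $(g+h_k)/\eta$. Hence
\begin{equation}\label{move}
r(x)\le(M+\eta)\mu,\qquad 1/T\le\tau\le1/T+\eta(g+h_k).
\end{equation}
If an arm makes moves at levels at least $k$, starting from a $k$-quiet state,
the expected sums of $\tau$, of $\rho$ and of $g+h_{k'}$ (where $k'$ is the
level of the move) are each at most $\eta$. Thus
\begin{equation}\label{small}
\E\sum_{\text{moves of this arm}}|s|\le3\eta .
\end{equation}

A bounded set $I_0$ of arms will be finished at the outset. Let
$m_0=\lceil(2/\eta)\log(1/\eta)\rceil$. Let $k_0$ be the least $k\ge0$ for
which fewer than $m_0$ arms satisfy $\P(\lev(\theta_i)>k)>\eta/2$. The set
$I_0$ consists of those arms, of all arms with $\E e(\theta_i)>\eta\mu/2$,
and, if $k_0>0$, of $m_0$ arms with $\P(\lev(\theta_i)\ge k_0)>\eta/2$. The
second group has fewer than $\lceil4/\eta\rceil$ members, since finishing that
many would contradict \eqref{excess}. So $|I_0|L\le\kappa T$ for small
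$\gamma$. Let $k^*$ be the largest level in $I_0$, or $0$ if $I_0$ is empty.
Then $\P(k^*<k_0)\le\eta$, and all arms outside $I_0$ start $k_0$-quiet.

\begin{definition}
Fix a root level $k\ge k_0$. The nodes of the \emph{level tree} are the
nondecreasing sequences $v$ in $\{k,\dots,K\}$ that start with $k$ and have
fewer than $D$ repetitions. Let $k(v)$ be the last entry, and let $d(v)$ be $D$
minus the number of repetitions. Children are obtained by appending one entry.

A \emph{plan} for an arm outside $I_0$ gives, for each node $v$ and
$k(v)$-quiet state, the probability of making a further $k(v)$-move rather
than waiting for the next node. Run the plan along the path from the root to
$v$, and let $z^i_v$ be the expected sum of the signatures of the moves made
at $v$. Let $Z$ be the set of vectors $z=(\sum_{i\notin I_0}z^i_v)_v$ obtained
in this way. Their coordinates are written $\tau_v,\rho_v,g_v,h_{v,j}$.
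\end{definition}

A node $v$ has length at most $D-d(v)+K+1$, so the dimension of $Z$ is bounded
in terms of $\eps$. The set $Z$ is a linear image of a polytope of polynomial
size. Indeed, let $y_{v,x}$ and $y'_{v,x}$ be the probabilities that a given
arm moves, respectively waits, in state $x$ at node $v$. Plans correspond to
the nonnegative solutions of
\[
y_{v,x}+y'_{v,x}=y'_{\mathrm{parent}(v),x}
+\sum_{\tilde x}y_{v,\tilde x}\,
\P(\text{a $k(v)$-move from $\tilde x$ ends in }x),
\]
with the initial law in place of $y'_{\mathrm{parent}(v),x}$ at the root.

Define weights $p_v(j)$, for $k(v)\le j\le K$, by
$\sum_{j'\le j}p_v(j')=\exp(-h_{v,j})$. Let $P_v$ be the product of the
weights along the path to $v$, and set
\begin{equation}\label{Phi}
\Phi(z)=\sum_vP_vc_v,\qquad
c_v=\rho_v+(k(v)+1)\eps\Big(\frac\Delta T-\tau_v\Big)^{+}
+\frac{d(v)\Delta}{T}\,g_v .
\end{equation}
Call $z\in Z$ \emph{admissible} if $\|z\|_\infty\le B+2$ and
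$\tau_v\le\Delta/T+2\kappa$ for all $v$. On the box with coordinates in
$[0,B+2]$, the function $\Phi$ is bounded and Lipschitz, with constants
depending only on $\eps$ and $B$. Cover the box by cubes of side $\kappa$. By
linear programming, pick an admissible point in each cube that contains one.
Let $\hat z^k$ maximize $\Phi$ among these points, to within $\eps$. We define
\[
\widehat V=D\Delta\sum_{i\in I_0}\E e(\theta_i)
+\mu T\,\E\,\Phi(\hat z^{\max(k^*,k_0)}).
\]

\subsection{Rare rewards}\label{s:rare}

Set $H=\lceil N_0/\eps\rceil$, $Q=H/\eps$, $D'=(2H+1)/\eps$, $R=D'+2H+1$ and
$m=\lceil T/D'\rceil$. If $T<D'/\eps$, exact dynamic programming takes
polynomial time. We therefore assume $T\ge D'/\eps$, so that
$Rm\le(1+\eps)^2T\le2T$.

\begin{definition}
Give each arm one of $Q$ colours. The game $\mathcal G$ has $R$ rounds, and
all colours are initially \emph{live}. In each round the player chooses one of
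two actions.
\begin{enumerate}
\item \emph{Search.} Choose integers $n_i\ge0$ for the arms of live colours,
with $\sum_in_i\le m$. Arm $i$ is pulled $n_i$ times or until its first hit.
In each colour that has a hit, the arm of least index with a hit becomes a
\emph{token}. The player collects that hit and learns the index and state of
the token. The colour ceases to be live, and its other arms are discarded.
\item \emph{Block.} Pull one token $m$ times and collect the rewards. The
player receives a \emph{block report}: the histogram of the block if it has
fewer than $H$ hits, and an overflow symbol otherwise.
\end{enumerate}
If a search creates tokens of mean at least $M\mu$, the one of least colour is
pulled in all remaining rounds. We call this a \emph{forced ending}.
\end{definition}

We now quantize the post-jump locations. Let $\mathcal Y$ be the set of
$R$-tuples of block reports; its size depends only on $\eps$ and $\mathcal A$.
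Consider a possible new token $x$, given by an arm and its state just after
its first hit. Let $Y\in\mathcal Y$ be the reports of its next $R$ blocks, and
put
\[
q_x(y)=\P_x(Y=y),\qquad w_x(y)=\E_x[\theta;Y=y]/\mu .
\]
The \emph{label} of $x$ is the value of its hit, together with $\infty$ if
$r(x)\ge M\mu$, and otherwise with the cell containing $(q_x,w_x)$ in a cubic
grid of side
\[
\delta=\frac{\eps}{Q\,|\mathcal Y|\,(2QM+17)} .
\]
There are boundedly many labels. Choose a representative token for each finite
label that occurs. The game $\widehat{\mathcal G}$ is defined like
$\mathcal G$, except that the blocks of a token with a finite label are drawn
from an independent copy of the representative.

In $\widehat{\mathcal G}$ the future depends on the past only through the
round number, the pull counts of the live arms, and the colours, labels and
block reports of the tokens. By backward induction, some optimal strategy is a
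deterministic function of the sequence of colours, labels and block reports
seen so far. Such a \emph{tree strategy} is specified by three things: a
decision tree of bounded size, which says at each node whether to search or
which token to pull; the colouring; and the integers $n_i(v)$ at the search
nodes $v$.

Fix the decision tree. For a colour $c$ that is live at a search node $v$,
perform the pulls prescribed for this colour along the path to $v$, including
those at $v$. Define
\begin{align*}
u_c(v)&=\P(\text{no hit}),\\
p_c(v,a)&=\P(\text{no hit before $v$, and a token of label $a$ at $v$})/(\mu T),\\
l_c(v)&=\E[r(x);\text{ no hit before $v$, and a token $x$ at $v$ with }
r(x)\ge M\mu]/\mu .
\end{align*}
By \eqref{conseq} these \emph{statistics} lie in $[0,15]$. The colours are
independent, so the probability of reaching a node is a product of factors
$u_c$, factors $\mu Tp_c$, and marginals of the representatives' $q$. In units
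of $\mu T$, the payoffs of first hits, blocks and forced endings are similar
products, with one factor $p_c$, $w$ or $l_c$ respectively. Since
$\mu T\le N_0$, the payoff in $\widehat{\mathcal G}$ divided by $\mu T$ is a
polynomial in the statistics, with degree and coefficients bounded in terms of
$\eps$ and $\mathcal A$.

The statistics can be built by adding the arms in order of index. Suppose that
arm $i$ receives colour $c$. Let $u^i,p^i,l^i$ be its statistics when it is
alone, and $u^i_-(v)$ the probability that it has no hit before $v$. The
update at $v$ is
\begin{equation}\label{update}
(u_c,\ p_c,\ l_c)\longmapsto
(u_cu^i,\ \ p_cu^i_-+u_cp^i,\ \ l_cu^i_-+u_cl^i).
\end{equation}
For each arm in turn, try every colour and every vector $(n_i(v))_v$ that
keeps the totals at most $m$. Then trim the list, as in \cite{IK}: keep one
partial strategy for each vector of totals $(\sum_in_i(v))_v$ and each cube of
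side $\zeta/n^2$ in the space of statistics. Here $\zeta>0$ is a small constant
depending on $\eps$ and $\mathcal A$. This takes polynomial time. We let
$\widehat V$ be the largest payoff in $\widehat{\mathcal G}$ of a surviving
strategy, over all decision trees.

\section{Error estimation for the value function}\label{s:err}

\begin{theorem}\label{lower}
In both regimes, $\widehat V\ge V-O(\eps)\mu T$.
\end{theorem}

The error splits into two terms for short arms and three terms for rare
rewards. We treat them in turn.

\subsection{Short arms: passage to the level tree}

Let $\mathbf x$ be a configuration, that is, a set of arms with their states.
Let $W(\mathbf x,k,t)$ be its optimal value over $t$ pulls when a safe arm
paying $(k+1)\eps\mu$ is also available. We use three facts.
\begin{enumerate}
\item[(W1)] $W$ is nondecreasing in $k$, in $t$ and in the set of arms.
\item[(W2)] Making adaptive pulls free of charge does not decrease $\E W$.
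Indeed, the former policy can still be imitated, with the same reward by
\eqref{wald}.
\item[(W3)] If $\mathbf x'$ is $\mathbf x$ without a finished arm of mean
$\theta$, then
$W(\mathbf x,k,t)\le te(\theta)+W(\mathbf x',\max(k,\lev\theta),t)$.
Indeed, its pulls can be replaced by pulls of the safe arm.
\end{enumerate}

Fix a root level $k\ge k_0$, and let $\mathbf x^0$ be the initial
configuration of the arms outside $I_0$. Starting from $\mathbf x^0$, we
sample a \emph{blind phase} at every node $v$ of the level tree. At step
$a=0,\dots,\Delta-1$, take an action that is optimal for
$W(\cdot,k(v),d(v)\Delta-a)$ in the current configuration. If it is not the
safe arm, make a $k(v)$-move on the chosen arm, with the outcome
\emph{conditioned not to jump}, and delete the arm if it is finished. The
phase is \emph{cut} as soon as the sum of the $h_{k(v)}$ over its moves reaches
$B$. All children of $v$ start from the final configuration. Let $S_v$ be the
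sum of the signatures of the moves at $v$, and let $S=(S_v)_v$.

Define $\widetilde\Phi$ like $\Phi(S)$, with two changes. In $c_v$, replace
$\tau_v$ by the number of moves divided by $T$, and call the result
$\tilde c_v$. Replace $p_v$ by the law $\tilde p_v$ with distribution function
$j\mapsto\prod_{\text{moves}}(1-h_j)$, where the mass at $k(v)$ is moved to
$k(v)+1$ if the phase was cut.

\begin{lemma}\label{blind}
$W(\mathbf x^0,k,D\Delta)\le\mu T\,\E\widetilde\Phi$.
\end{lemma}

\begin{proof}
Fix $v$, put $t=d(v)\Delta$, and condition on the configuration $\mathbf x$ at
the start of $v$. Given the blind phase, mark each move independently with
probability $h_{k(v)}$. Attach to each mark a value with the law of $\theta$
given that the move jumps. Let $j$ be the maximum of $k(v)$ and the levels of
these values, raised to $k(v)+1$ if there is no mark and the phase was cut.
Given the phase, $j$ has law $\tilde p_v$.

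Regard the first mark on an arm as a true jump, and the later history of that
arm as a simulation made by the player. The true arms then move with their
correct laws. They agree with the blind phase until the first mark. Up to and
including that move, Bellman's equation and (W2) show that the collected
reward plus $W$ is a submartingale. Here each arm that finishes without
jumping is removed by (W3), and $te(\theta)$ is added to the reward.

Suppose there is a mark. We restore the horizon to $t$ by (W1), and treat the
remaining true moves as free by (W2). We then remove the finished arms by
(W3). Finally we add the simulated arms and raise the level to $j$ by (W1). If
there is no mark, either the remaining horizon is $t-\Delta$, or the phase was
cut and (W1) allows horizon $t$ and level $j$.

The expected total excess of the removed arms is at most $\mu\,\E g_v$, where
$g_v$ is the coordinate of $S_v$. Writing $\mathbf x'$ for the final blind
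configuration, we obtain
\[
W(\mathbf x,k(v),t)\le\E\Big[\mu T\tilde c_v+\sum_j\tilde p_v(j)\,
W\big(\mathbf x',j,t-\Delta\one_{\{j=k(v)\}}\big)\Big].
\]
Since $W(\cdot,\cdot,0)=0$, induction from the leaves gives the result.
\end{proof}

\subsection{Short arms: passage to independent plans}

This is the central step. The vector $S$ comes from a strategy that couples
all the arms. We show that it nevertheless lies close to $Z$.

\begin{lemma}\label{decouple}
Some admissible $z$ satisfies $\Phi(z)\ge\E\widetilde\Phi-3\eps$.
\end{lemma}

\begin{proof}
Let $F(\lambda)=\max_{z\in Z}\langle\lambda,z\rangle\ge0$. As $Z$ is compact
and convex,
\begin{equation}\label{dist}
\operatorname{dist}_\infty(S,Z)
=\max_{\|\lambda\|_1\le1}\{\langle\lambda,S\rangle-F(\lambda)\}.
\end{equation}

\emph{Step 1: one direction.} Fix $\lambda$ with $\|\lambda\|_1\le1$.
Maximizing over the plans of one arm is an optimal stopping problem on the
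tree. Its value $f_{i,v}$ vanishes on finished states and satisfies
\begin{equation}\label{snell}
f_{i,v}(x)=\max\Big\{\sum_{v'\text{ child of }v}f_{i,v'}(x),\ \
\langle\lambda_v,s\rangle+\E f_{i,v}(x')\Big\},
\end{equation}
where $s$ and $x'$ are the signature and outcome of a $k(v)$-move from $x$. By
\eqref{small}, $0\le f_{i,v}\le3\eta$. Put
$F_v(\mathbf x)=\sum_if_{i,v}(x_i)$, so that
$F(\lambda)=F_{\mathrm{root}}(\mathbf x^0)$.

Write $f=f_{i,v}$ and $h=h_{k(v)}$, and let $\E^0$ be the expectation for one
move conditioned not to jump. Then $\E f(x')=(1-h)\E^0f(x')$, and
\eqref{snell} gives
\begin{equation}\label{drift}
\langle\lambda_v,s\rangle+\E^0f(x')\le f(x)+3\eta h,
\qquad\text{hence}\qquad \E^0f(x')\le f(x)+2|s| .
\end{equation}
Let $\mathcal M_v$ be the sum of the martingale differences
$f(x')-\E^0f(x')$ over the moves at $v$. Sum \eqref{drift} over all moves and
nodes, and use $F_v\ge\sum_{v'}F_{v'}$ at the end of each phase. This yields
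\begin{equation}\label{dual}
\langle\lambda,S\rangle-F(\lambda)\le\sum_v\big(\mathcal M_v+3\eta(B+1)\big).
\end{equation}
The function $\varphi(y)=6\eta y-y^2$ is increasing and $6\eta$-Lipschitz on
$[0,3\eta]$, and $\varphi(0)=0$. By \eqref{drift},
\[
\operatorname{Var}^0f(x')=\varphi(\E^0f(x'))-\E^0\varphi(f(x'))
\le\varphi(f(x))-\E^0\varphi(f(x'))+12\eta|s| .
\]
Also by \eqref{drift}, the expectation of $F_v$ at the start of $v$ is at most
$F(\lambda)+2\sum_{u<v}\E|S_u|$, the sum being over the ancestors of $v$.
Summing the variances, we get
\begin{equation}\label{var}
\E\mathcal M_v^2\le6\eta F(\lambda)+12\eta\sum_{u\le v}\E|S_u| .
\end{equation}

\emph{Step 2: the excess.} Let $G_v=\sum_{u\le v}g_u$, computed from $S$.
Define $\lambda^v$ by
$\langle\lambda^v,z\rangle=\sum_{u\le v}(g_u-\tau_u)/(2(D+K))$. It has norm at
most $1$, and \eqref{excess} gives $2(D+K)F(\lambda^v)\le1$. By \eqref{move},
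$S$ satisfies $\sum_{u\le v}\tau_u\le2+\eta G_v+o(1)$. Therefore
\begin{equation}\label{G}
(1-\eta)G_v\le3+o(1)+2(D+K)\{\langle\lambda^v,S\rangle-F(\lambda^v)\}.
\end{equation}
Taking expectations and using \eqref{dual} gives $\E G_v\le4$. Hence every
$\E|S_u|$ is bounded in terms of $\eps$ and $B$.

\emph{Step 3: all directions.} Let
$\Lambda=\{\lambda:\|\lambda\|_1\le1,\ F(\lambda)\le B+1\}$. Choose
$\Lambda_0\subset\Lambda$ containing all the $\lambda^v$, such that the pairs
$(\lambda,F(\lambda))$, $\lambda\in\Lambda_0$, are $\kappa/(2B+2)$-dense in
$\ell^1$ among the pairs with $\lambda\in\Lambda$. Its size can be bounded in
terms of $\eps,B,\kappa$. Put
\[
\Xi=\max_{\lambda\in\Lambda_0}(\langle\lambda,S\rangle-F(\lambda))^+ .
\]
By \eqref{dual} and \eqref{var}, $\E\Xi=o(1)$. By \eqref{G},
$\max_vG_v\le4+3(D+K)\Xi$. Moreover
$0\le\widetilde\Phi\le2(M+1)+2\max_vG_v$. So the event
$\{\Xi>\kappa/(3(D+K))\}$ has probability $o(1)$ and contributes $o(1)$ to
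$\E\widetilde\Phi$. Fix an outcome outside this event with
$\widetilde\Phi\ge\E\widetilde\Phi-\eps$.

For this outcome $G_v\le5$, $\|S\|_\infty\le B+1$ and
$\tau_v\le\Delta/T+o(1)$. Only $\lambda\in\Lambda$ can give a positive value
in \eqref{dist}, so $\operatorname{dist}_\infty(S,Z)\le\Xi+\kappa/2\le\kappa$.
A nearest point $z\in Z$ is admissible. Since
$|\prod(1-h)-\exp(-\sum h)|\le\sum h^2$, the weights of $\widetilde\Phi$ and
$\Phi(S)$ differ by at most $e^{-B}+o(1)$. Their payoffs differ by $o(1)$ and
are bounded in terms of $\eps$ alone. Thus
$|\widetilde\Phi-\Phi(S)|\le\eps$ by the choice of $B$ and $\eta$, and
$|\Phi(S)-\Phi(z)|\le\eps$ by the choice of $\kappa$.
\end{proof}

\subsection{Rare rewards: passage to the coloured game}

\begin{lemma}\label{colour}
For some colouring, the value of $\mathcal G$ is at least $V-O(\eps)\mu T$.
\end{lemma}

\begin{proof}
Let $\pi$ be an optimal deterministic policy, defined arbitrarily on histories
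of probability zero. We first simulate it in rounds, without colours, by
reading the tapes ahead of it. An arm is \emph{fresh} until a hit has been
read on it. Advance $\pi$ as long as the entry that it requests has been read.
At an unread entry, proceed as follows.
\begin{itemize}
\item If the arm is not fresh, read its next $m$ entries. This is a block.
\item If it is fresh, continue $\pi$ under the hypothesis that all unread
entries are zero. Take the first $m$ unread entries of fresh arms that it
would request, or all of them if there are fewer. Read them, stopping on each
arm at its first hit. This is a search.
\end{itemize}
The \emph{score} of an arm is the number of hits read on it divided by $H$,
plus $1$ if its first hit has been read and left it with mean at least $M\mu$.
The rounds end when $\pi$ ends, or when the total score is at least $1$ after
a round. We call the latter an \emph{alarm}.

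Suppose that a round starts when $\pi$ has made $t<T$ pulls. Fewer than $H$
hits have been read. On each arm, $\pi$ has consumed all blocks except
possibly the last. If no hit is read from the start of one search to the start
of the next, the hypothesis was correct in between. The first of these two
searches then read $m$ entries, and $\pi$ has consumed them all. Hence all
earlier rounds but at most $2H$ supplied $m$ consumed entries each. The present
round therefore has number at most $t/m+2H+1$, and at least $(T-t)/m$ of the
$R$ rounds remain after it.

Now colour the arms independently and uniformly. A player of $\mathcal G$ can
carry out the same simulation, by sampling what the game hides from its
conditional law. This concerns the entries of discarded arms, and the order of
the entries in a block. Given the reports, both are independent of the future
of the arms in play. At an alarm, unless the ending is forced, the player
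spends the remaining rounds on a token of score above $1/2$, if there is one.
An overflow reveals that the score is at least $1$, so this rule can be
applied.

Call arm $j$ \emph{good} if, when the simulation ends, the other arms have
total score below $1/2$, and none of those with a hit has the colour of $j$. A
good arm is never discarded. If there is no alarm, the player collects all the
reward $X_j$ that $\pi$ draws from it. If there is an alarm, $j$ is the only
arm of score above $1/2$, and the only one that can force the ending. It
receives at least $T-t$ further pulls, so the player again collects at least
$X_j$.

It remains to bound the reward of the arms that are not good. The colourless
simulation, followed by the remaining pulls of $\pi$, is a policy with at most
$3T$ pulls. By \eqref{conseq}, any such policy has expected reward at most
$15\mu T$, and expected total score at most $15\mu T/H+4/(M-1)=O(\eps)$. Lemma
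\ref{product} gives
\[
\sum_j\E\big[X_j;\text{ the other arms have total score}\ge1/2\big]
=O(\eps)\mu T .
\]
Otherwise fewer than $H/2$ other arms have a hit. The colouring is independent
of the simulation, so one of them has the colour of $j$ with conditional
probability at most $H/(2Q)\le\eps$. This costs at most $\eps V$. Some
colouring does at least as well as the average.
\end{proof}

\subsection{Rare rewards: quantization and trimming}

\begin{lemma}\label{quant}
The payoffs of any strategy in $\mathcal G$ and in $\widehat{\mathcal G}$
differ by at most $\eps\mu T$.
\end{lemma}

\begin{proof}
Pass from one game to the other one colour at a time. Every intermediate game
has value at most $(2QM+15)\mu T$. Indeed, the blocks of a token with a finite
label pay at most $2TM\mu$. The first hits and forced endings can be collected
by a bandit policy with at most $2T$ pulls that simulates the other tokens.

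Condition on the history up to the creation of a token $x$ with a finite
label, in the colour being changed. Prescribe its successive block reports to
be $y\in\mathcal Y$. Let $A(y)$ be the expected later payoff from all other
sources, and $n(y)\le2T$ the expected number of later pulls of this token. The
conditional later payoff is
\[
\sum_{y\in\mathcal Y}\{q_x(y)A(y)+\mu w_x(y)n(y)\}.
\]
Replacing $x$ by its representative changes each $q_x(y)$ and $w_x(y)$ by at
most $\delta$, and does not change $A$ or $n$. For fixed $y$, acting as if the
reports were $y$ is a strategy, so $\E A(y)\le(2QM+15)\mu T$. Each colour thus
contributes at most $\delta|\mathcal Y|(2QM+17)\mu T=\eps\mu T/Q$.
\end{proof}

\begin{lemma}\label{trim}
For every colouring, the value of $\widehat{\mathcal G}$ is at most
$\widehat V+\eps\mu T$.
\end{lemma}

\begin{proof}
Follow the choices of an optimal tree strategy arm by arm, each time replacing
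the partial strategy by the survivor in its cube. The totals are preserved. By
\eqref{update}, the error in $u_c$ grows by at most $\zeta/n^2$ per arm, so it
stays below $\zeta/n$. The errors in $p_c$ and $l_c$ then grow by at most
$15\zeta/n+\zeta/n^2$ per arm, and end below $16\zeta$. The normalized payoff
is Lipschitz in the statistics, with a constant depending only on $\eps$ and
$\mathcal A$. It suffices to take $\zeta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

For short arms, (W1)--(W3) give
\[
V\le D\Delta\sum_{i\in I_0}\E e(\theta_i)
+\E\,W(\mathbf x^0,\max(k^*,k_0),D\Delta).
\]
By Lemmas \ref{blind} and \ref{decouple} and the choice of $\kappa$, one has
$W(\mathbf x^0,k,D\Delta)\le\mu T(\Phi(\hat z^k)+5\eps)$ for every $k\ge k_0$.
This proves the claim. For rare rewards, combine Lemmas \ref{colour},
\ref{quant} and \ref{trim}. \qed

\section{Construction of an $\eps$-optimal policy}\label{s:pol}

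The computations of Section \ref{s:approx} already contain a policy. For rare
rewards, play in $\mathcal G$ the tree strategy that attains $\widehat V$, and
stop at time $T$.

For short arms we first define a \emph{nominal process}. Finish the arms of
$I_0$, and stop if $k^*<k_0$. Otherwise let $z=\hat z^{k^*}$ and start at the
root of its level tree. The phase at node $v$ is as follows.
\begin{enumerate}
\item Run the plans of all arms at $v$, independently. If they need more than
$T(\tau_v+\kappa)$ pulls, stop for good at that limit. We call this an
\emph{overrun}.
\item If $k(v)>0$, pull a finished arm of level $k(v)$ exactly
$\lfloor(\Delta-T\tau_v)^+\rfloor$ times.
\item Append to $v$ the largest level finished so far, or $0$ if no arm is
finished. Stop if the result is not a node.
\end{enumerate}
The policy follows the nominal process until the end of the first stage
(initial stage or phase) in which an arm of positive excess is finished. From
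then on it pulls only such an arm. It is stopped at time $T$.

\begin{theorem}\label{upper}
In both regimes, the expected reward of this policy is at least
$\widehat V-O(\eps)\mu T$.
\end{theorem}

\begin{proof}
For rare rewards, the strategy makes at most $(1+\eps)^2T$ pulls. The claim
follows from Lemma \ref{quant} and the remark after \eqref{conseq}.

For short arms, a phase takes at most $\Delta+3\kappa T$ pulls. Put
\[
T'=\lceil\kappa T+(D+K+1)(\Delta+3\kappa T)\rceil\le(1+3\eps)T .
\]
By the same remark, we may let the policy run until $T'$. The phase at $v$
ends at least $d(v)\Delta$ pulls before $T'$, and the initial stage at least
$D\Delta$ pulls before $T'$.

Credit the nominal process with $D\Delta e(\theta_i)$ for each $i\in I_0$. In
a phase $v$ without overrun, credit it with $r(x)$ for each move from a state
$x$, with $k(v)\eps\mu$ for each pull in step 2, and with
$d(v)\Delta e(\theta_i)$ for each arm that it finishes.

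\emph{The expected credit.} Fix $k^*\ge k_0$ and a node $v$. Run the plans
along the path to $v$, regardless of levels and overruns. In this experiment
the arms are independent. For $u\le v$, let $\bar z_u$ be the conditional
expected signature of phase $u$ given the states at its start. Each coordinate
of $\bar z_u$ is a sum of independent terms in $[0,3\eta]$, by \eqref{small},
and $\E\bar z_u=z_u$. So $\E\|\bar z_u-z_u\|_\infty=o(1)$.

Given the past, the probability that no arm finishes above level $j$ in phase
$u$ is $\prod_i(1-q_i)$, where $q_i\le\eta$ and $\sum_iq_i$ is the coordinate
$h_{u,j}$ of $\bar z_u$. This probability therefore differs from
$\exp(-h_{u,j})$, computed from $z$, by $o(1)$ in $L^1$. By induction along
the path, the observed levels lead to $v$ with probability $P_v+o(1)$. Ignoring
overruns, the expected credit at $v$ on this event is at least
\[
\mu T\{P_v(c_v-\eps\Delta/T)-o(1)\}.
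\]

The number of pulls required by the plans at $u$ has mean $T\tau_u$ and
variance at most $LT\tau_u$. An overrun at $u$ implies, for each $i$, that the
arms other than $i$ require more than $T(\tau_u+\kappa)-L$ pulls. This event is
independent of arm $i$, and has probability $o(1)$ by Chebyshev's inequality.
So overruns remove only a fraction $o(1)$ of the expected credit of each arm
in the experiment, and only $o(1)\mu T$ of the credit from step 2.

We sum over $v$, using $\sum_vP_v\le D+K$. The event $\{k^*<k_0\}$ has
probability at most $\eta$, and $\Phi$ is bounded. The expected total credit
is therefore at least $\widehat V-(2\eps+o(1))\mu T$.

\emph{From credit to reward.} Before the policy leaves the nominal process,
its pulls pay at least the credits for moves and for step 2. Afterwards each
pull pays $M\mu+e(\theta_i)$, while those credits are at most $(M+\eta)\mu$ per
pull by \eqref{move}. Hence, if the nominal process finishes at most one arm
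of positive excess, the sum of the means pulled by the policy covers the whole
credit, up to $\eta\mu T'$. Otherwise the further loss is at most
\[
D\Delta\sum_{i\ne j}e(\theta_i)\one_{\{e(\theta_j)>0\}},
\]
the sum being over the arms finished by the nominal process. By Lemma
\ref{product} and \eqref{conseq}, its expectation is at most
$2T\cdot4\cdot4\mu\cdot4/(M-1)=O(\eps)\mu T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{short}]
By Theorems \ref{lower} and \ref{upper} and Lemma \ref{scale}, the policy
earns at least $(1-O(\eps))V$ in both regimes. For short arms, the algorithm
solves a number of linear programs that depends only on $\eps$. Each has size
polynomial in the input, times a constant depending on $\eps$. This proves
Theorem \ref{short}.

Under Assumption \ref{A}, take $\gamma$ from Section \ref{s:short} and $N_0$
from Lemma \ref{trunc}, and compute $\mu$. If $\mu T\le N_0$, use Section
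\ref{s:rare}. Otherwise apply the algorithm for short arms to the truncated
arms of Lemma \ref{trunc}. These have polynomially many states, and any policy
for them has the same expected reward in the original problem. Rescaling
$\eps$ completes the proof.
\end{proof}

\section{Example}\label{s:ex}

The following instance is of the kind used in \cite{GM13} to show that the
relaxation loses a factor of two. Take $n=T$ Bernoulli arms, with $\theta_i=1$
with probability $p=T^{-2}$ and $\theta_i=0$ otherwise. It is optimal to try
new arms until one pays and then keep it. As $T\to\infty$,
\[
V=\sum_{t=1}^T\big(1-(1-p)^t\big)\longrightarrow\frac12 .
\]
In the relaxation, try each arm with probability $T/(T+1)$, and pull it $T$
times in all if it pays. This is feasible and earns $T/(T+1)$, while
$U\le nTp=1$. So $U\to1$, and no comparison with $U$ can prove a ratio above
$1/2$.

These arms have depth $1$, and for large $T$ they are all $0$-quiet. Consider
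plans that try $\Delta$ new arms in each phase, as long as any remain. Along
the path of constant level, $g_v\to1/D$ and $\tau_v\to1/D$, while $\rho_v$ and
the $h_{v,j}$ tend to zero. Formula \eqref{Phi} gives
\[
\Phi\longrightarrow\sum_{d=1}^D\frac d{D^2}=\frac12+\frac1{2D}.
\]
The level tree weights each discovery by the time that remains, which is the
information that the relaxation discards.

\appendix
\section{Auxiliary results}

\subsection{Proof of Lemma \ref{scale}}

The pull counts of a policy are feasible for the relaxation, so $V\le U$.
Conversely, take optimal rules $N_i$. Keep each arm independently with
probability $1/4$, and run the rules of the kept arms one after another until
time $T$. The arms before $i$ use at most $T/2$ pulls with probability at
least $1/2$, independently of arm $i$. In that case arm $i$, if kept, receives
at least $N_i/2$ pulls. By \eqref{wald}, $V\ge U/16$.

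Any stopping rules $N_i\le T$ become feasible if each is run only with
probability $T/\max(T,\sum_i\E N_i)$. Hence
\[
\sum_i\E\,\theta_iN_i\le\mu\Big(T+\sum_i\E N_i\Big).
\]
Let $N_i=T$ on $\{r_i>\mu\}$ and $N_i=\min(\sigma_i,T)$ elsewhere. This is a
stopping rule, and it gives
\[
T\sum_i\E[r_i;r_i>\mu]\le
\mu\Big(T+\sum_i\E\sigma_i+T\sum_i\P(r_i>\mu)\Big),
\]
which is \eqref{excess}. \qed

\subsection{Proof of Lemma \ref{product}}

The product argument below is familiar from two-party coin-flipping protocols.
Fix a partition $(I,J)$ of the arms. After $t$ pulls, let $A_t$ be the largest
conditional expectation of $\sum_{i\in I}a_i$ that can be reached by further
pulls in $I$, with at most $3T$ pulls in $I$ altogether. Define $A'_t$ in the
same way for $J$ and the $a'_j$. Each pull changes only one of the two
quantities, and does not increase it in conditional expectation. So $A_tA'_t$
is a supermartingale. Since stopping at once is allowed,
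\[
\E\Big[\sum_{i\in I}a_i\sum_{j\in J}a'_j\Big]\le A_0A'_0\le\alpha\alpha' .
\]
Under a uniformly random partition, each ordered pair $i\ne j$ lies in
$I\times J$ with probability $1/4$. Averaging gives the result. \qed

\end{document}
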